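\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1.23in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\F}{\mathcal{F}}
\DeclareMathOperator{\tors}{tors}
\DeclareMathOperator{\supp}{Supp}
\DeclareMathOperator{\rk}{rank}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{section}

\begin{document}

\title{Smooth Concordance of Positive Alternating Knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is conjectured that distinct positive knots are never concordant. We prove this for alternating knots, up to Conway mutation. Consequently, pairwise non-mutant prime positive alternating knots are linearly independent in the smooth concordance group. The proof uses blow-ups of the opposite orientation to bring a branched double cover within reach of Donaldson's diagonalization theorem.
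\end{abstract}
\maketitle

\section{Introduction}

A recurring theme in knot concordance is that positivity should force rigidity (see, e.g., \cite{Lit,Bak,Sto,BDL,BG,Bon}). A knot is \emph{positive} if it has a diagram with only positive crossings. Two knots are \emph{concordant} if they cobound a smoothly embedded annulus in $S^3\times[0,1]$. The conjecture that concerns us says that \emph{every concordance class contains at most one positive knot}; see \cite{Sto,Bon}.

For torus knots, Litherland \cite{Lit} proved linear independence. Baker \cite{Bak} showed that the slice-ribbon conjecture would imply the statement for fibered positive knots. Baader, Dehornoy and Liechti \cite{BDL} proved that each class contains only finitely many positive knots.

In this article we consider the knots that are both positive and alternating. Up to mirroring, these are the \emph{special alternating} knots. Stoimenow \cite{Sto} showed that concordant knots of this kind have the same Alexander polynomial, and Boninger \cite{Bon} improved this to an isomorphism of rational Alexander modules. Such invariants leave many different knots undistinguished, already in genus one. For sums of two-bridge knots, the question is answered by Lisca's work on lens spaces \cite{Lis}.

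We show that the concordance class of a positive alternating knot determines it up to a sequence of Conway mutations. Write $Y(K)$ for the double cover of $S^3$ branched along $K$.

\begin{thm}\label{thm:main}
Let $K$ and $K'$ be positive alternating knots. If they are concordant, or more generally if $Y(K)$ and $Y(K')$ are smoothly rational homology cobordant, then $K$ and $K'$ are mutants.
\end{thm}

Mutants have orientation-preservingly diffeomorphic branched double covers. Thus Theorem~\ref{thm:main} completely classifies these 3-manifolds up to rational homology cobordism: two of them are cobordant exactly when they are diffeomorphic. If $K$ is prime and has no essential Conway sphere, the theorem says that $K'$ is isotopic to $K$ or to its reverse. Since positive alternating knots are closed under connected sum, we also obtain the following.

\begin{cor}\label{cor:independent}
Let $\{K_i\}$ be a family of pairwise non-mutant prime positive alternating knots. Then:
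\begin{enumerate}[label=\textup{(\arabic*)}]
\item the $Y(K_i)$ are linearly independent in the rational homology cobordism group;
\item the $K_i$ are linearly independent in the smooth concordance group.
\end{enumerate}
\end{cor}

\begin{proof}
Suppose that $\sum a_i[Y(K_i)]=0$, and set
\[
K=\mathop{\#}_{a_i>0}a_iK_i,\qquad K'=\mathop{\#}_{a_i<0}|a_i|K_i .
\]
By Theorem~\ref{thm:main} these are mutants, so $Y(K)\cong Y(K')$. Each $Y(K_i)$ is prime \cite{KT} and is not $S^3$. If some $a_i$ is nonzero, the uniqueness of prime decompositions gives an index $j$ with $a_ia_j<0$ and $Y(K_i)\cong Y(K_j)$. Theorem~\ref{thm:main} then makes $K_i$ and $K_j$ mutants, a contradiction. This proves (1). Part (2) follows because $K\mapsto Y(K)$ induces a homomorphism between the two groups.
\end{proof}

The same argument compares $K$ with other knots in its concordance class. It shows that the minimality of reduced alternating diagrams persists, in the following form, under concordance. Let $c(K)$ be the crossing number of $K$, and let $c(D)$ be the number of crossings of a diagram $D$.

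\begin{thm}\label{thm:crossing}
Let $K$ be a positive alternating knot, and let $J$ be concordant to $K$. Let $D$ be a diagram of $J$ that is either alternating or positive. Then $D$ has at least $c(K)$ positive crossings. If $c(D)=c(K)$, then $J$ is a mutant of $K$.
\end{thm}

Our formulation of one step in terms of blow-ups follows the work of Aceto, McCoy and Park on line configurations \cite{AMP}. They begin with an indefinite 4-manifold whose negative part is carried by a configuration of spheres. They separate the spheres by blowing up with $\CP^2$ instead of $\overline{\CP}^2$, remove them, and apply Donaldson's theorem \cite{Don}. They then study the supports of the resulting vectors in the standard lattice.

Here a concordance supplies the indefinite manifold, and the regions of an alternating diagram supply the spheres. The proof has two steps. In Section~\ref{sec:inequality}, we blow up once for each crossing of $K$. This makes the spheres disjoint and of square zero, and we remove them by surgery. Because $K$ is positive, the exceptional classes produce a characteristic vector of the least possible norm. This forces the crossings of $K$ to reappear as coordinates in Donaldson's lattice, and counting supports gives $c(D)\geq c(K)$. In Section~\ref{sec:equality}, we show that equality in the count identifies the lattices of the two diagrams. A theorem of Greene \cite{Gre} then gives the mutations.

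Several ingredients have other precedents. The blow-ups and surgeries have the effect of passing between the two definite fillings of $Y(K)$ used in \cite{OS,Gre}, and a similar move for Seifert spaces appears in \cite{CP}. Characteristic vectors with entries $\pm1$ are used to control lattice embeddings in \cite{SSW,Gre}. McCoy and Park \cite{MP} use lattice embeddings for special alternating links to study unlinking numbers.

Our results fall short of the full conjecture in two respects. Branched double covers cannot detect mutation or reversal, although other methods do so in examples \cite{KL}. We also need at least one of the two knots to be alternating; Appendix~\ref{app:seifert} records what else we can say when the other is merely positive. This leaves the following.

\begin{ques}
Can a positive alternating knot be concordant to a mutant that is not isotopic to it? Can it be concordant to a non-alternating positive knot?
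\end{ques}

\section{Diagrams and branched double covers}\label{sec:definitions}

All manifolds are smooth, compact and oriented. Graphs may have multiple edges.

\begin{defn}
Let $G$ be a connected graph with oriented edge set $E$, and regard $E$ as an orthonormal basis of $\Z^E$. The \emph{flow lattice} $\F(G)$ is the sublattice $H_1(G;\Z)\subset\Z^E$.
\end{defn}

Suppose that $G$ is a plane graph without bridges, with faces $f_0,\dots,f_m$. Each edge lies on two different faces and occurs in their oriented boundaries with opposite signs. Hence
\begin{equation}\label{eq:faces}
\sum_{i=0}^m\partial f_i=0,\qquad \sum_{i=0}^m\partial f_i\cdot\partial f_i=2|E|.
\end{equation}
The vectors $\partial f_1,\dots,\partial f_m$ form a basis of $\F(G)$.

Let $D$ be a reduced alternating diagram of a knot $J$. Then $c(D)=c(J)$, by the theorem of Kauffman, Murasugi and Thistlethwaite; see \cite[Chapter~5]{Lic}. The circles of the all-$A$ smoothing of $D$ bound the regions of one checkerboard colour, which we call \emph{shaded}. Recall that the $A$-smoothing is the oriented smoothing precisely at the positive crossings.

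\begin{defn}
The \emph{Tait graph} of $D$ is the plane graph with a vertex for each shaded region and an edge for each crossing.
\end{defn}

This graph has no loops or bridges, and its faces correspond to the unshaded regions. We normalize the signature so that the positive trefoil has $\sigma=2$, and choose the sign of the Seifert form and the orientation of $Y(J)$ accordingly. For a Seifert surface $S$ of $J$, let $\Lambda(S)$ denote $H_1(S;\Z)$ with the symmetrized Seifert form. This is an even form of signature $\sigma(J)$.

We use the following standard facts. For (1), see \cite[Section~3]{OS} and \cite[Section~3]{Gre2}. For (2) and (3), see \cite{GL}. For (4), see \cite{CG}.

\begin{thm}\label{thm:standard}
Let $J$ be a knot. In \textup{(1)} and \textup{(2)}, suppose that $J$ has a reduced alternating diagram $D$ whose Tait graph $G$ has faces $f_0,\dots,f_m$.
\begin{enumerate}[label=\textup{(\arabic*)}]
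\item $Y(J)$ bounds a 4-manifold $X_G$ obtained by attaching 2-handles to $B^4$ along $m$ unknots, with one clasp between the $i$-th and the $j$-th for each edge common to $f_i$ and $f_j$. Its intersection lattice is $\F(G)$, and the $i$-th handle represents $\partial f_i$.
\item If $D$ has $n_-$ negative crossings, then $\sigma(J)=m-n_-$.
\item For every Seifert surface $S$ of $J$, the manifold $Y(J)$ bounds a 4-manifold $X_S$ with intersection form $\Lambda(S)$.
\item $H_1(Y(J);\Z)$ has odd order. If $J$ is concordant to $K$, then $Y(J)$ is rational homology cobordant to $Y(K)$.
\end{enumerate}
\end{thm}

In (1), push the spanning disks of the unknots into $B^4$ and cap them with the cores of the handles. This gives embedded spheres $S_1,\dots,S_m\subset X_G$ with $[S_i]=\partial f_i$. Two of them meet in one transverse double point for each edge common to the corresponding faces, and all of these points have the same sign.

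We also need the combinatorial part of Greene's work on mutation. An isometry of flow lattices yields a 2-isomorphism of Tait graphs, which is in turn realized by mutations.

\begin{thm}[{\cite{Gre}}]\label{thm:greene}
If the Tait graphs of two reduced alternating knot diagrams have isometric flow lattices, then the two knots are mutants.
\end{thm}

A vector $\xi$ in an integral lattice is \emph{characteristic} if $\xi\cdot x\equiv x\cdot x\pmod 2$ for every $x$ in the lattice. The next lemma is well known.

\begin{lem}\label{lem:characteristic}
Let $D$ be a reduced alternating knot diagram with Tait graph $G$ and with $n_-$ negative crossings. Then $\F(G)$ contains a characteristic vector $\xi$ with $\xi\cdot\xi=n_-$. If $n_-=0$, then $G$ is bipartite.
\end{lem}

\begin{proof}
At each crossing, one corner lies between the two incoming strands and the opposite corner lies between the two outgoing strands. Call these the \emph{sink} and the \emph{source}. They are shaded exactly when the crossing is negative. Along the boundary of any region, sinks and sources alternate.

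Along the edge of each negative crossing, send one unit of flow from the region containing the sink to the region containing the source. The alternation around shaded regions shows that this defines a vector $\xi\in\F(G)$, and $\xi\cdot\xi=n_-$. The alternation around an unshaded region $f$ shows that it meets an even number of positive crossings. Thus $\xi\cdot\partial f\equiv\partial f\cdot\partial f\pmod 2$. Since the faces generate $\F(G)$, the vector $\xi$ is characteristic. If $n_-=0$, then $\xi=0$, so every cycle of $G$ has even length.
\end{proof}

By a theorem of Nakamura \cite{Nak}, a reduced alternating diagram of a positive alternating knot $K$ is positive. Its Tait graph $G$ is therefore bipartite, its shaded surface is a Seifert surface, and
\begin{equation}\label{eq:K}
|E(G)|=c(K),\qquad \rk\F(G)=\sigma(K)=2g_4(K),
\end{equation}
where $g_4$ is the smooth slice genus. The last equality holds because $\sigma\leq 2g_4$ and the shaded surface has first Betti number $\rk\F(G)$.

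Finally, let $D$ be any positive diagram of a knot $J$, and let $S$ be the surface given by Seifert's algorithm. Rudolph \cite{Rud} proved that $S$ has genus $g_4(J)$. The surface $S$ retracts onto the \emph{Seifert graph} $\Gamma$, whose vertices are the Seifert circles and whose edges are the crossings. Let $\Gamma_1,\dots,\Gamma_k$ be the blocks of $\Gamma$ that are not bridges. Each $\Gamma_j$ is the Tait graph of a positive alternating link diagram, and the corresponding subsurface of $S$ is isotopic to the shaded surface of that diagram; see \cite{Cro}. Hence, as groups,
\begin{equation}\label{eq:blocks}
\Lambda(S)=\F(\Gamma_1)\oplus\dots\oplus\F(\Gamma_k).
\end{equation}
The form restricts to the flow form on each summand, but different summands need not be orthogonal.

\section{Lattices}

We give $\Z^N$ the standard inner product. The \emph{support} $\supp(x)$ of a vector is the set of coordinates at which it is nonzero. The support of a set of vectors is the union of their supports.

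Let $G$ be a connected bipartite graph with edge set $E$. Colour its vertices black and white, and orient every edge from black to white. Set
\[
s_v=\sum_{e\ni v}e\quad\text{for each vertex }v,\qquad\qquad w=\sum_{e\in E}e .
\]
Then $\F(G)$ is the orthogonal complement of the $s_v$ in $\Z^E$. Moreover, $w$ is the sum of the $s_v$ over the black vertices, and
\[
s_v\cdot s_v=s_v\cdot w=\deg v .
\]
These equalities make the vectors $s_v$ rigid.

\begin{lem}\label{lem:rigid}
Let $t_v\in\Z^N$ be vectors indexed by the vertices of $G$, with $t_u\cdot t_v=s_u\cdot s_v$ for all $u,v$. Suppose that some $\chi\in\{\pm1\}^N$ satisfies $\chi\cdot t_v=\deg v$ for all $v$. Then there is an isometry $\Z^N\cong\Z^E\oplus\Z^{N-|E|}$ taking each $t_v$ to $s_v$. In particular, the orthogonal complement of the $t_v$ is isometric to $\F(G)\oplus\Z^{N-|E|}$.
\end{lem}

\begin{proof}
After changing the signs of coordinates, we may assume that $\chi=(1,\dots,1)$. The coordinates $x_i$ of $t_v$ satisfy
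\[
\sum_i x_i(x_i-1)=t_v\cdot t_v-\chi\cdot t_v=0,
\]
so each is $0$ or $1$. Consequently $|\supp(t_u)\cap\supp(t_v)|=s_u\cdot s_v$ for all $u,v$. In particular, distinct vertices of the same colour have disjoint supports.

For $u$ black and $v$ white, put $P_{uv}=\supp(t_u)\cap\supp(t_v)$. These sets are pairwise disjoint, and $|P_{uv}|$ is the number of edges joining $u$ to $v$. For fixed $u$, their sizes add up to $\deg u=|\supp(t_u)|$, so they partition $\supp(t_u)$. The same holds for fixed $v$. Matching each $P_{uv}$ with the edges from $u$ to $v$ gives the isometry.
\end{proof}

The second lemma bounds the number of coordinates that the faces of a plane graph can occupy.

\begin{lem}\label{lem:count}
Let $H$ be a connected plane graph without bridges, and let $\varphi\colon\F(H)\to\Z^N$ be an isometric embedding. Then
\[
|\supp(\varphi(\F(H)))|\leq|E(H)|.
\]
If equality holds, then $\varphi(\F(H))$ is a primitive sublattice of $\Z^N$.
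\end{lem}

\begin{proof}
Let $x_0,\dots,x_n$ be the images of the face boundaries. They generate the image and add up to zero. So each coordinate in the support is nonzero on at least two of them, and contributes at least $2$ to $\sum_i x_i\cdot x_i$. By \eqref{eq:faces} this sum is $2|E(H)|$, which proves the inequality.

If equality holds, each coordinate in the support is $1$ on some $x_i$, is $-1$ on some $x_j$, and vanishes on the others. In that case join $i$ to $j$. The resulting graph on $\{0,\dots,n\}$ is connected: the $x_i$ in any component add up to zero, whereas any $n$ of the $x_i$ are linearly independent. Now suppose that $\sum_i a_ix_i\in\Z^N$, with $a_i\in\Q$ and $a_0=0$. Then $a_i-a_j\in\Z$ whenever $i$ is joined to $j$, so all the $a_i$ are integers.
\end{proof}

\section{Proof of $c(D)\geq c(K)$}\label{sec:inequality}

For the rest of the article, $K$ is a positive alternating knot and $G$ is the Tait graph of a reduced alternating diagram of $K$. We write $E$ for its edge set, oriented from black to white, and $f_0,\dots,f_m$ for its faces. By \eqref{eq:K}, we have $|E|=c(K)$ and $m=\sigma(K)$.

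The next proposition contains all of the four-dimensional input.

\begin{prop}\label{prop:filling}
Let $V$ be a positive-definite 4-manifold with $\partial V=Y(K)$. Let $\Lambda\subset H_2(V;\Z)/\tors$ be a sublattice of finite odd index and of rank $n$, and let $\xi$ be a characteristic vector of $\Lambda$. Then
\[
\xi\cdot\xi\geq n-m.
\]
If equality holds, then there is an isometric embedding $\Lambda\hookrightarrow\F(G)\oplus\Z^{n-m}$.
\end{prop}

\begin{proof}
Consider the closed manifold $Z=V\cup_{Y(K)}(-X_G)$. It has $b^+(Z)=n$ and $b^-(Z)=m$. Since $H_1(Y(K);\Z)$ has odd order, the Mayer--Vietoris sequence shows that $\Lambda\oplus(-\F(G))$ has finite odd index in $H_2(Z;\Z)/\tors$. The lattice $\F(G)$ is even, so $\xi$ is characteristic in this sublattice. As the index is odd, $\xi$ is also characteristic in $H_2(Z;\Z)/\tors$.

The negative part of $Z$ is carried by the spheres $S_1,\dots,S_m\subset -X_G$, which satisfy
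\[
[S_i]\cdot[S_j]=-\partial f_i\cdot\partial f_j .
\]
With this orientation, all of their intersection points are positive. We blow up with $\CP^2$ once for each edge $e\in E$. If $e$ lies on $f_i$ and $f_j$ with $i,j\geq1$, we blow up at the corresponding point of $S_i\cap S_j$. If $e$ lies on $f_i$ and $f_0$, we blow up at a point of $S_i$ lying on no other sphere. The result is
\[
Z'=Z\#|E|\,\CP^2,\qquad H_2(Z';\Z)/\tors=\bigl(H_2(Z;\Z)/\tors\bigr)\oplus\Z^E,
\]
where we identify the exceptional classes, of square $+1$, with the edges. The proper transforms $S_1',\dots,S_m'$ are pairwise disjoint embedded spheres.

Blowing up a positive double point lowers the intersection number of the two spheres by one. So the exceptional class appears in their proper transforms with opposite signs. We can therefore choose the signs of the exceptional classes so that
\begin{equation}\label{eq:transform}
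[S_i']=[S_i]+\partial f_i,\qquad\text{with }\partial f_i\in\Z^E .
\end{equation}
In particular, each $S_i'$ has square zero. Let $I$ be the span of the classes $[S_i']$. The $\partial f_i$ form a basis of the primitive sublattice $\F(G)\subset\Z^E$, so $I$ is a primitive isotropic sublattice of rank $m$. Hence $U=I^\perp/I$ is unimodular, of rank
\[
N=n+|E|-m .
\]

\begin{claim}
The lattice $U$ is isometric to $\Z^N$.
\end{claim}

\begin{proof}[Proof of Claim]
Form $Z''$ by replacing a neighbourhood $S^2\times D^2$ of each $S_i'$ with $B^3\times S^1$. The classes $[S_i']$ are linearly independent, so these surgeries do not change $b_1$. They lower the Euler characteristic by $2m$ and preserve the signature. Thus $b^+$ and $b^-$ both drop by $m$, and $Z''$ is a closed positive-definite manifold with $b_2(Z'')=N$.

Every class in $I^\perp$ is represented in the complement of the spheres. This gives a form-preserving map $I^\perp\to H_2(Z'';\Z)/\tors$. It vanishes on $I$, since the target is definite. The induced map on $U$ is an isomorphism, because $U$ is unimodular of rank $N$. Donaldson's theorem \cite{Don} states that the intersection form of a closed smooth positive-definite 4-manifold, with any fundamental group, is standard. This proves the claim.
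\end{proof}

The vectors $s_v\in\Z^E$ are orthogonal to all flows, so they lie in $I^\perp$ by \eqref{eq:transform}. Hence so does $w$. The lattice $\Lambda$ also lies in $I^\perp$, and it is orthogonal to $\Z^E$. Now put
\[
\chi=\xi+w\in I^\perp .
\]
This class is characteristic in $H_2(Z';\Z)/\tors$, so its image in $U\cong\Z^N$ is characteristic. All coordinates of that image are odd, which gives
\[
\xi\cdot\xi+|E|=\chi\cdot\chi\geq N=n+|E|-m .
\]
This is the required inequality.

If equality holds, then all coordinates of $\chi$ are $\pm1$. Moreover, $\chi\cdot s_v=w\cdot s_v=\deg v$ for every vertex $v$. By Lemma~\ref{lem:rigid}, the orthogonal complement in $U$ of the images of the $s_v$ is isometric to $\F(G)\oplus\Z^{n-m}$. The lattice $\Lambda$ embeds in this complement.
\end{proof}

We apply the proposition in two situations. In both, $J$ is a knot with a diagram $D$.
\begin{enumerate}[label=(\Alph*)]
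\item\label{case:alt} $D$ is reduced and alternating, with Tait graph $H$. The manifold $Y(J)$ is rational homology cobordant to $Y(K)$, and $\sigma(J)\geq\sigma(K)$.
\item\label{case:pos} $D$ is positive, with Seifert surface $S$ and Seifert graph $\Gamma$. The knot $J$ is concordant to $K$.
\end{enumerate}

\begin{thm}\label{thm:inequality}
In both situations, $\sigma(J)=\sigma(K)$ and $D$ has at least $c(K)$ positive crossings. Moreover:
\begin{itemize}
\item in situation \ref{case:alt}, $\F(H)$ embeds with finite index in $\F(G)\oplus\Z^{n_-}$, where $n_-$ is the number of negative crossings of $D$;
\item in situation \ref{case:pos}, $\Lambda(S)$ embeds with finite index in $\F(G)$.
\end{itemize}
\end{thm}

\begin{proof}
Let $W$ be a rational homology cobordism from $Y(J)$ to $Y(K)$.

First consider situation \ref{case:alt}. Put $V=X_H\cup W$ and $\Lambda=\F(H)$, and let $n$ be the rank of $\Lambda$. Since $H_2(W;\Z)$ is finite, the index of $\Lambda$ in $H_2(V;\Z)/\tors$ divides the odd number $|H_1(Y(J);\Z)|$. In particular, $V$ is positive-definite. The vector $\xi$ of Lemma~\ref{lem:characteristic} satisfies
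\[
\xi\cdot\xi=n_-=n-\sigma(J)\leq n-m .
\]
By Proposition~\ref{prop:filling}, equality holds. So $\sigma(J)=\sigma(K)$, and there is an embedding
\[
\F(H)\hookrightarrow\F(G)\oplus\Z^{n_-}\subset\Z^E\oplus\Z^{n_-}.
\]
It has finite index in $\F(G)\oplus\Z^{n_-}$, since the ranks agree. As $G$ has no bridges, every edge lies in the support of some flow. The image of $\F(H)$ is thus supported on all $|E|+n_-$ coordinates, and Lemma~\ref{lem:count} gives
\begin{equation}\label{eq:countA}
c(K)+n_-\leq|E(H)|=c(D).
\end{equation}

Now consider situation \ref{case:pos}. The signature and the slice genus are concordance invariants, and $S$ has genus $g_4(J)$. By \eqref{eq:K}, the rank and the signature of $\Lambda(S)$ both equal $m$. So $\Lambda(S)$ is positive-definite and even. Apply Proposition~\ref{prop:filling} with $V=X_S\cup W$, with $\Lambda=\Lambda(S)$ and with $\xi=0$; the index is odd as before. We obtain an embedding $\varphi\colon\Lambda(S)\to\F(G)\subset\Z^E$ of finite index in $\F(G)$. Its image is supported on all of $E$. By \eqref{eq:blocks} and Lemma~\ref{lem:count},
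\begin{equation}\label{eq:countB}
c(K)=|E|\leq\sum_{j=1}^k|\supp(\varphi(\F(\Gamma_j)))|\leq\sum_{j=1}^k|E(\Gamma_j)|\leq c(D).
\end{equation}
In each situation, $D$ has at least $c(K)$ positive crossings.
\end{proof}

\section{The case $c(D)=c(K)$}\label{sec:equality}

We begin with alternating diagrams.

\begin{lem}\label{lem:equalityA}
In situation \ref{case:alt}, if $c(D)=c(K)$, then $J$ is a mutant of $K$.
\end{lem}

\begin{proof}
By \eqref{eq:countA}, we have $n_-=0$, and equality holds in Lemma~\ref{lem:count}. The image of $\F(H)$ is therefore primitive in $\Z^E$. It also has finite index in $\F(G)$, so it equals $\F(G)$. Now apply Theorem~\ref{thm:greene}.
\end{proof}

For positive diagrams we need one more observation.

\begin{lem}\label{lem:orthogonal}
Let $D$ be a positive diagram of a knot $J$. If the summands in \eqref{eq:blocks} are pairwise orthogonal, then $J$ is a positive alternating knot.
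\end{lem}

\begin{proof}
We work in $S^2$ and use induction on $c(D)$. Suppose first that no Seifert circle has crossings on both sides. Then the Seifert circles bound the regions of one checkerboard colour. Since all crossings are positive, $D$ is alternating.

Otherwise, let $C$ be a Seifert circle with crossings on both sides. Then $C$ is a cut vertex of $\Gamma$, and we call the components of $\Gamma-C$ \emph{branches}. Suppose that four crossings $e_1,e_1',e_2,e_2'$ occur in this cyclic order along $C$, where $e_1,e_2$ lead to one branch and $e_1',e_2'$ lead to another. There is a cycle of $\Gamma$ through $e_1,e_2$ and a cycle through $e_1',e_2'$ that share only the vertex $C$. They lie in different blocks and are represented by curves in $S$ that cross exactly once. The symmetrized Seifert form agrees modulo $2$ with the intersection form of $S$. So the two cycles are not orthogonal, contrary to the hypothesis.

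Thus the branches partition the crossings along $C$ in a non-crossing way. It follows that the crossings leading to some branch are consecutive along $C$. This branch, together with an arc of $C$ containing those crossings, is enclosed by a circle that meets $D$ in two points. Hence $D$ is a connected sum of two positive diagrams with fewer crossings. Each inherits the hypothesis, so both summands are positive alternating knots, and so is $J$.
\end{proof}

\begin{lem}\label{lem:equalityB}
In situation \ref{case:pos}, if $c(D)=c(K)$, then $J$ is a mutant of $K$.
\end{lem}

\begin{proof}
All the inequalities in \eqref{eq:countB} are equalities. The first of them shows that the lattices $\varphi(\F(\Gamma_j))$ have pairwise disjoint supports, so they are pairwise orthogonal. By Lemma~\ref{lem:orthogonal}, $J$ has a reduced alternating diagram $D'$. This diagram is in situation \ref{case:alt}, so Theorem~\ref{thm:inequality} gives
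\[
c(K)\leq c(D')=c(J)\leq c(D)=c(K).
\]
Lemma~\ref{lem:equalityA} now applies to $D'$.
\end{proof}

We can now prove the two theorems of the introduction.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:standard}(4), it suffices to treat the case where $Y(K)$ and $Y(K')$ are rational homology cobordant. Exchanging the knots if necessary, assume that $\sigma(K')\geq\sigma(K)$. A reduced alternating diagram of $J=K'$ is then in situation \ref{case:alt}. Theorem~\ref{thm:inequality} gives $c(K')\geq c(K)$ and $\sigma(K')=\sigma(K)$. The equality of signatures allows us to exchange the roles of the two knots, so $c(K)\geq c(K')$ as well. By Lemma~\ref{lem:equalityA}, they are mutants.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:crossing}]
If $D$ is positive, apply Theorem~\ref{thm:inequality} and Lemma~\ref{lem:equalityB}. If $D$ is alternating, remove its nugatory crossings. This does not change the signs of the other crossings, and it produces a diagram in situation \ref{case:alt}. Theorem~\ref{thm:inequality} gives the bound. If $c(D)=c(K)$, the bound shows that no crossing was removed, and Lemma~\ref{lem:equalityA} applies.
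\end{proof}

\appendix
\section{Seifert lattices of positive knots}\label{app:seifert}

The embedding in situation \ref{case:pos} is always an isomorphism. The extra ingredient is the equality of determinants, which follows from \cite{Sto}; we include its short proof.

\begin{prop}
Let $J$ be a positive knot that is concordant to a positive alternating knot $K$ with Tait graph $G$. Let $S$ be the Seifert surface of any positive diagram of $J$. Then $\Lambda(S)\cong\F(G)$. In particular, $H_1(Y(J);\Z)\cong H_1(Y(K);\Z)$.
\end{prop}

\begin{proof}
Let $A$ be a Seifert matrix of $S$, and let $B$ be a Seifert matrix of the shaded surface of $K$. By Theorem~\ref{thm:inequality}, both have size $m$ and both have positive-definite symmetrization. Since the knots are concordant, $A\oplus(-B)$ vanishes on an $m$-dimensional subspace of $\Q^m\oplus\Q^m$; see \cite{Lev}. By definiteness, this subspace meets each summand trivially. So it is the graph of a matrix $P\in GL_m(\Q)$, and $A=P^TBP$.

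We have $\det(A-A^T)=\det(B-B^T)=1$, so $\det P=\pm1$. Hence $\Lambda(S)$ and $\F(G)$ have the same determinant, and the finite-index embedding of Theorem~\ref{thm:inequality} is onto. The two lattices present the first homology groups of $Y(J)$ and $Y(K)$, which gives the last statement.
\end{proof}

\end{document}
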